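\documentclass[leqno,a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\G{{\Gamma}}\def\D{{\Delta}}\def\g{{\gamma}}\def\s{{\sigma}}
\def\o{{\omega}}\def\O{{\Omega}}\def\eps{{\varepsilon}}\def\la{{\lambda}}
\def\ua{{\uparrow}}\def\da{{\downarrow}}
\def\opsi{{\overline{\psi}}}\def\oP{{\overline{P}}}
\def\cX{{\mathcal X}}\def\cM{{\mathcal M}}
\def\sH{{\mathsf H}}\def\sV{{\mathsf V}}\def\sA{{\mathsf A}}
\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}
\def\<{\langle}\def\>{\rangle}
\def\Tr{\mathop{\mathrm{Tr}}\nolimits}
\def\Re{\mathop{\mathrm{Re}}}\def\Im{\mathop{\mathrm{Im}}}

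\begin{document}

\title{Superconducting phase in the Hubbard model\\
at every attractive coupling and every density\\
on regular graphs of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Hubbard model with nearest-neighbor hopping and on-site
attraction on locally tree-like expander graphs, such as random regular
graphs, which are the finite versions of the Bethe lattice. Take any
coupling $U<0$, any density in $(0,2)$ and any sufficiently low positive
temperature. We prove spontaneous $U(1)$-symmetry breaking (SSB) and
off-diagonal long range order (ODLRO), provided that the degree is large.
The degree stays fixed in the infinite-volume limit. No expansion in $U$
or $1/U$ is used, so the result covers the whole BCS--BEC crossover. It
also gives N\'eel order in the half-filled repulsive model for every
$U>0$. The core of the proof is a non-perturbative form of the Cooper
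instability: every normal solution of the dynamical mean-field equations
for a partially filled band is unstable at low temperature.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Introduction}

The theory of Bardeen, Cooper and Schrieffer (\cite{BCS}) predicts that
electrons in a partially filled band become superconducting at low
temperature whenever they attract each other. Rigorous derivations from a
Hamiltonian have mostly dealt with the reduced BCS model, where each Cooper
pair interacts equally with all the others (see e.g.\ \cite{BP}). Kashima
(\cite{K1}, \cite{K2}, \cite{K3}) proved SSB and ODLRO for this model in an
imaginary magnetic field at weak coupling. In the introduction of
\cite{K2} he raised the same question for short range interactions
without the imaginary field, and explained why it is beyond his method.

The basic model with a short range attraction is the Hubbard model with
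$U<0$. On a bipartite graph at half filling its pair order is equivalent
to N\'eel order in the repulsive model, one of the problems listed by Lieb
in \cite{L2}. Long range order in the ground state follows from Lieb's
theorems if the two sublattices have macroscopically different sizes
(\cite{L1}, \cite{SQ}). Recently Mishra and Senthilkumar (\cite{MS}) proved
it on $\Z^d$ at half filling for large $|U|$, in the ground state for
$d\ge2$ and at low temperature for $d\ge4$. Their starting point is a
comparison with the Heisenberg model, which has no counterpart at
intermediate coupling. Much of our picture of that regime comes from
dynamical mean-field theory (DMFT), the limit of large coordination number
(\cite{MV}, \cite{GKKR}). Its numerical solution shows superconductivity
from weak to strong coupling (\cite{KMS}). However, the DMFT equations
contain an interacting impurity problem. To our knowledge the existence
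of an ordered phase for all $U$ has not been proved even for these
equations.

In this paper we prove SSB and ODLRO in the sense of Yang (\cite{Y}) for
every $U<0$ and every density, on locally tree-like expanders of large
finite degree. The Hamiltonian contains only nearest-neighbor hopping and
the on-site interaction. We do not obtain the result on $\Z^d$, since we
use the spectral gap of the graph to exclude slow variations of the
phase of the order parameter.

Let us describe the key ideas informally. For large degree a site sees its
neighbors as a Gaussian bath whose covariance is its own Green function
$G$. If we linearize this self-consistency condition around a normal
solution, we obtain a matrix $\cX(\o,\nu)\ge0$ indexed by Matsubara
frequencies. Instability in the sense of Thouless (\cite{T}) means
$\|\cX\|>1$. For $U=0$ the matrix is diagonal and its norm tends to $1$ at
low temperature. So the problem is marginal, and we must find a strict
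gain without knowing whether the normal solution is a Fermi liquid, an
insulator of pairs or something else. We assume $\|\cX\|\le1$ and argue in
three steps.
\begin{enumerate}[(1)]
\item The equation of motion and a Lee--Yang theorem show that the
 interaction scatters a fixed fraction of any low frequency pair into a
 window of high frequencies. This bounds the resolvent of the low
 frequency block of $\cX$.
\item The Ward identity for a time-dependent complex magnetic field bounds
 $G$ by this resolvent. We obtain $\int_0^\beta G(\tau)d\tau\le C$
 uniformly in the inverse temperature $\beta$. In a metal this integral
 would grow like $\log\beta$.
\item This bound lets us wind the phase of one spin component by $2\pi$
 with almost no effect other than a Berry phase. It follows that the
 density is within $C/\log\beta$ of $0$ or $2$.
\end{enumerate}
Hence for a partially filled band the order parameter cannot take small
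positive values. It is large in a strong symmetry breaking field, so by
continuity it stays large when the field is lowered to the order of the
inverse volume.

Several of our tools are known. A Lee--Yang theorem for the attractive
Hubbard model in a pairing field was proved by Rayudu, Misawa, Zhao and
Takahashi (\cite{RMZT}), and a related stability property is used in
\cite[Lemma 2.3]{MS}. We need a version with sources that are non-local in
time, and we prove it by the method of Lieb and Sokal (\cite{LS}). Our
scalar product is a form of Lieb's spin reflection positivity (\cite{L1}).
Lemma \ref{lem_szasz} follows Knese's proof of Sz\'asz-type inequalities
(\cite{Kn}). Step (3) is an imaginary time relative of the twist arguments
of \cite{LSM}, \cite{O}. The cavity construction is the standard one of
\cite{GKKR}, and Lemma \ref{lem_odd} is a multi-time variant of a theorem
of Hastings (\cite{H}).

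The paper is organized as follows. The remainder of this section contains
the main results and examples. Section \ref{sec_form} sets up the
time-ordered expectations and the DMFT equations. Section \ref{sec_inst}
proves the instability. Section \ref{sec_proof} transfers it to finite
degree, with the help of two general lemmas proved in Appendix \ref{app}.

\subsection{Models and the main results}\label{subsec_model}

Let $\G$ be a finite, simple, connected $k$-regular graph. Let $c_{x\s}$
$(x\in\G,\ \s\in\{\ua,\da\})$ be the annihilation operators on the
Fermionic Fock space. Set $n_{x\s}:=c_{x\s}^*c_{x\s}$ and
$\D_x:=c_{x\da}c_{x\ua}$. With the chemical potential $\mu\in\R$ and the
symmetry breaking field $\g\ge0$ the Hamiltonian is
\begin{align}
&\sH:=-\frac1{\sqrt k}\sum_{x\in\G}\sum_{y\sim x}\sum_\s c_{x\s}^*c_{y\s}
+\sum_{x\in\G}\mathsf h_x,\label{eq_H}\\
&\mathsf h_x:=U\left(n_{x\ua}-\tfrac12\right)\left(n_{x\da}-\tfrac12\right)
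-\mu(n_{x\ua}+n_{x\da})-\g(\D_x+\D_x^*).\notag
\end{align}
The factor $k^{-1/2}$ fixes the unit of energy so that the band width on
the Bethe lattice is of order one. Let $\<\cdot\>_{\G,\mu,\g}$ be the Gibbs
state at inverse temperature $\beta$. The density and the order parameter
are
\[
\rho_\G(\mu,\g):=\frac1{|\G|}\sum_x\<n_{x\ua}+n_{x\da}\>_{\G,\mu,\g},\qquad
m_\G(\mu,\g):=\frac1{|\G|}\sum_x\<\D_x\>_{\G,\mu,\g}.
\]

Set $(\sA f)(x):=k^{-1}\sum_{y\sim x}f(y)$. We call $\G$ an
\emph{$\eps$-expander} if
\begin{itemize}
\item $k\ge1/\eps$,
\item every eigenvalue of $\sA$ other than $\pm1$ has modulus at most $\eps$,
\item in case $\G$ is bipartite, some automorphism exchanges its two sides.
\end{itemize}
A sequence $(\G_L)$ of $k$-regular graphs is \emph{locally tree-like} if for
every $r$ the proportion of vertices lying on a cycle of length at most $r$
tends to $0$. Then $|\G_L|\to\infty$ and the local limit is the Bethe
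lattice of degree $k$.

\begin{theorem}\label{thm_main}
For any $U<0$ and $\delta\in(0,1)$ there exists $\beta_0<\infty$ such that for
any $\beta\in[\beta_0,\infty)$ there exist $c,\eps>0$ with the following
property. Let $(\G_L)$ be a locally tree-like sequence of $\eps$-expanders
of a fixed degree, and let $\mu_L$ satisfy
$\rho_{\G_L}(\mu_L,0)\in[\delta,2-\delta]$. Then
\begin{enumerate}[(i)]
\item (SSB)
\[
\inf_{\g>0}\ \liminf_{L\to\infty}\ m_{\G_L}(\mu_L,\g)\ge c,
\]
\item (ODLRO)
\[
\liminf_{L\to\infty}\frac1{|\G_L|^2}\sum_{x,y\in\G_L}
\<\D_x^*\D_y\>_{\G_L,\mu_L,0}\ge c.
\]
\end{enumerate}
\end{theorem}

On a bipartite graph let $(-1)^x$ be $1$ on one side and $-1$ on the other.
Let $\mathbf S_x$ be the spin operator at $x$.

\begin{corollary}\label{cor_neel}
For any $U>0$ there exists $\beta_0<\infty$ such that for any
$\beta\in[\beta_0,\infty)$ there exist $c,\eps>0$ with the following
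property. Every locally tree-like sequence of bipartite $\eps$-expanders
of a fixed degree satisfies
\[
\liminf_{L\to\infty}\frac1{|\G_L|^2}\sum_{x,y\in\G_L}(-1)^x(-1)^y
\<\mathbf S_x\cdot\mathbf S_y\>_{\G_L,0,0}\ge c.
\]
\end{corollary}

The corresponding statement about the DMFT equations is Theorem
\ref{thm_inst}.

\begin{remark}
The constant $\beta_0$ does not depend on the degree. The constants
$c,\eps$ come from compactness arguments and depend on $U,\delta,\beta$. In
particular we make no claim about the limit $\beta\to\infty$ at a fixed
degree.
\end{remark}

\subsection{Examples}

\begin{example}[Random regular graphs]
By Friedman's theorem (\cite{F}), with probability tending to $1$ all the
eigenvalues of $\sA$ on a uniformly random $k$-regular graph, except the top
one, have modulus at most $3/\sqrt k$. The expected number of cycles of a
given length is bounded. Thus for every large $k$ Theorem \ref{thm_main}
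applies to typical $k$-regular graphs, and Corollary \ref{cor_neel} applies
to their bipartite double covers.
\end{example}

\begin{example}[Ramanujan graphs]
For a prime $p\equiv1\pmod4$ the Cayley graphs of \cite{LPS} have degree
$p+1$, diverging girth and non-trivial eigenvalues of $\sA$ of modulus at
most $2\sqrt p/(p+1)$. There are bipartite and non-bipartite families. They
satisfy our conditions if $p$ is large.
\end{example}

\section{Formulation}\label{sec_form}

\subsection{Time-ordered expectations}\label{subsec_time}

In this subsection and the next, $\G$ is any finite set and
\begin{equation}\label{eq_general}
\sH=\sum_{x,y,\s}t_{xy}c_{x\s}^*c_{y\s}
+\sum_xU_x\left(n_{x\ua}-\tfrac12\right)\left(n_{x\da}-\tfrac12\right)
-\sum_x\g_x(\D_x+\D_x^*),
\end{equation}
where $t$ is real symmetric, $U_x\le0$ and $\g_x\ge0$. For even or odd
operators $A_j$ and $\beta\ge\tau_1>\dots>\tau_n\ge0$ set
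\[
\<A_1(\tau_1)\cdots A_n(\tau_n)\>:=
\frac{\Tr(e^{-(\beta-\tau_1)\sH}A_1e^{-(\tau_1-\tau_2)\sH}\cdots
A_ne^{-\tau_n\sH})}{\Tr e^{-\beta\sH}}.
\]
Other orders of the times are reduced to this one by permuting the factors,
with a sign for each exchange of two odd operators. Exponentials inside
$\<\cdot\>$ are defined by their power series. H\"older's inequality and the
Dyson expansion give
\begin{align}
&|\<A_1(\tau_1)\cdots A_n(\tau_n)\>|\le\prod_j\|A_j\|,\label{eq_holder}\\
&\<X\>_{\sH+\sV}=\frac{\<Xe^{-\int\sV}\>_\sH}{\<e^{-\int\sV}\>_\sH},\qquad
\<e^{-\int\sV}\>_\sH\ge e^{-\beta\|\sV\|},\label{eq_dyson}
\end{align}
where $\sV$ is even and self-adjoint and $\int\sV:=\int_0^\beta\sV(\tau)d\tau$.

Inside $\<\cdot\>$ we write $\psi_{x\s}(\tau)$, $\opsi_{x\s}(\tau)$ for
$c_{x\s}(\tau)$, $c_{x\s}^*(\tau)$. These fields anticommute, and we extend
them antiperiodically in $\tau$. If $K$ is an operator on
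$L^2(\G\times[0,\beta])$, expressions like $\opsi_\ua K\psi_\ua$ denote the
two fields integrated against the kernel of $K$.

Let $\cM:=\frac\pi\beta(2\Z+1)$. For $\o\in\cM$ set
$e_\o(\tau):=\beta^{-1/2}e^{i\o\tau}$ and
$\hat f(\o):=\int_0^\beta e^{-i\o\tau}f(\tau)d\tau$. At a given site set
\[
\psi_{\s,\o}:=\int\overline{e_\o}\,\psi_\s,\quad
\opsi_{\s,\o}:=\int e_\o\opsi_\s,\quad
P_\o:=\psi_{\da,-\o}\psi_{\ua,\o},\quad
\oP_\o:=\opsi_{\ua,\o}\opsi_{\da,-\o}.
\]
Let $\Theta_\la$ be the Fourier multiplier
$\theta_\la(\o):=\max\{1-|\o|/\la,0\}$. Its convolution kernel is the
antiperiodization of the Fej\'er kernel on $\R$. So the kernel is real and
even, has $L^1$-norm at most $1$, and is an approximate identity as
$\la\to\infty$.

The expectations are invariant under time translations and spin rotations,
and under $U(1)$-gauge transformations if all $\g_x$ vanish. In the
occupation number basis $\sH$ is real symmetric and $c_{x\s}^*$ is the
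transpose of the real matrix $c_{x\s}$. Hence the expectations of products
of fields are real. Transposing inside the trace shows that they are
invariant under the order reversing map
$\psi(\tau)\leftrightarrow\opsi(\beta-\tau)$, which exchanges $P_\o$ and
$\oP_\o$.

\subsection{Lee--Yang property and positivity}

Set $\xi:=(\opsi_\ua,\psi_\da)$ and $\zeta:=(\opsi_\da,\psi_\ua)$. Then
\begin{equation}\label{eq_block}
\xi\begin{pmatrix}A&-M\\N^T&B\end{pmatrix}\zeta
=\opsi_\ua A\opsi_\da+\psi_\da B\psi_\ua-\opsi_\ua M\psi_\ua-\opsi_\da N\psi_\da.
\end{equation}
A \emph{source} is a quadratic form
$Q=\xi K\zeta+\frac12\xi K_1\xi+\frac12\zeta K_2\zeta$ with bounded kernels,
$K_1,K_2$ being antisymmetric. We also allow the blocks $A,B$ of $K$ to
contain multiplication by constants $a_x,b_x$. These stand for the terms
$\sum_x\int(a_x\D_x^*+b_x\D_x)$. We call $Q$ \emph{accretive} if the operator
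\[
\mathbb K_Q:=\begin{pmatrix}K&-K_1\\K_2&K^T\end{pmatrix}
\]
satisfies $\mathbb K_Q+\mathbb K_Q^*\ge0$. For $Q=\xi K\zeta$ this means
$K+K^*\ge0$. For instance $zP_\o$, $z\oP_\o$, $z\int\D_x$ and
$z\int\D_x^*$ are accretive if $\Re z\ge0$.

For an even polynomial $X$ in spinless fields $\psi,\opsi$ let $X_\s$ be its
copy with spin $\s$, and let $X^c$ be obtained by complex conjugation of the
coefficients.

\begin{lemma}\label{lem_LY}
\begin{enumerate}[(i)]
\item Let $Q_1,\dots,Q_n$ be sources. If $\sum z_jQ_j$ is accretive for all
 $z$ in an open set $D\subset\C^n$, then $\<e^{\sum z_jQ_j}\>\ne0$ on $D$.
\item If all $\g_x$ vanish and $K^*=-K$, then $\<e^{\xi K\zeta}\>$ is real.
\item If all $\g_x$ vanish, then $(X,Y):=\<X^c_\da Y_\ua\>$ is a positive
 semi-definite Hermitian form on even polynomials. We write
 $\|X\|:=(X,X)^{1/2}$. Moreover $\|X^c\|=\|X\|$.
\end{enumerate}
\end{lemma}

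\begin{proof}
Divide $[0,\beta]$ into intervals of length $h$. Replace $e^{-h\sH}$ by the
normal ordered exponential $:e^{-h\sH}:\ =1-h\sH+O(h^2)$ and use the
coherent state formula for the trace (see e.g.\ \cite{NO}). The fields
become step functions with values in a finite-dimensional Grassmann
algebra. Up to normalization $\<X\>$ is replaced by the Berezin integral
\begin{equation}\label{eq_berezin}
\int X\,e^{Q_0}\prod_i(1+g_i\overline\D_i\D_i).
\end{equation}
Here $i$ runs over pairs of a site $x$ and an interval, $g_i:=h|U_x|$,
$\overline\D_i:=\opsi_{i\ua}\opsi_{i\da}$, $\D_i:=\psi_{i\da}\psi_{i\ua}$, and
\[
Q_0=-\sum_\s\opsi_\s M_0\psi_\s+h\sum_i\g_x(\overline\D_i+\D_i)
\]
with a real matrix $M_0$. By \eqref{eq_block} $Q_0$ is accretive. The
discrete $n$-point functions are bounded by $C^n$, and they converge as
$h\to0$ to the time-ordered ones at distinct times. Thus the generating
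functions converge locally uniformly. Restriction to step functions
preserves accretivity.

(i): We claim that $\int e^Q\prod_i(1+g_i\overline\D_i\D_i)\neq0$ whenever
$\mathbb K_Q+\mathbb K_Q^*>0$. Without the product the integral is a
Pfaffian whose square is $\pm\det\mathbb K_Q\ne0$. We insert the factors one
by one. Suppose that the claim holds for the integral $I(Q)$ containing
some of them, and let $i$ be a new index. For small $\eta>0$ the function
\[
p(a,b):=I\bigl(Q+(a-\eta)\overline\D_i+(b-\eta)\D_i\bigr)
\]
is affine in each variable and has no zero with $\Re a,\Re b>0$. We must
show that $(1+g_i\partial_a\partial_b)p(\eta,\eta)\ne0$. This is clear if
$\kappa:=\partial_a\partial_bp=0$. Otherwise write
$\partial_bp=\kappa(a+u)$. This function is the limit of $p/b$ as
$b\to+\infty$, so Hurwitz' theorem gives $\Re u\ge0$. Therefore
\[
(1+g_i\partial_a\partial_b)p(\eta,\eta)
=p\Bigl(\eta,\eta+\frac{g_i}{\eta+u}\Bigr)\ne0,
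\]
which proves the claim. Apply it to $Q_0+\sum z_jQ_j+\eta'\xi\zeta$ and let
$\eta'\searrow0$, $h\to0$. The limit is entire in $z$ and equals $1$ at
$z=0$. Hurwitz' theorem implies (i).

(ii): For $X=e^{\xi K\zeta}$ the integral \eqref{eq_berezin} is a real linear
combination of principal minors of even size of an anti-Hermitian matrix.
Such minors are real.

(iii): Note that
$\overline\D_i\D_i=\opsi_{i\ua}\psi_{i\ua}\opsi_{i\da}\psi_{i\da}$. Expanding
the product, we can write the discrete form as
$\sum_Sw_S\overline{I_S(X)}I_S(Y)$. Here $w_S\ge0$ and
$I_S(X):=\int Xe^{-\opsi M_0\psi}\prod_{i\in S}\opsi_i\psi_i$, which
satisfies $I_S(X^c)=\overline{I_S(X)}$.
\end{proof}

By taking limits, (iii) extends to polynomials which contain fields or
occupation numbers at sharp times.

\subsection{The self-consistent equations}\label{subsec_dmft}

For a Hamiltonian \eqref{eq_general} and a site $x$ set
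\[
G_x(\tau):=\<\psi_{x\ua}(\tau)\opsi_{x\ua}(0)\>,\qquad
F_x(\tau):=\<\psi_{x\da}(0)\psi_{x\ua}(\tau)\>.
\]
By the symmetries these determine all the $2$-point functions at $x$. The
eigenfunction expansion shows that $G=G_x$ has the form
\begin{equation}\label{eq_spectral}
G(\tau)=\int\frac{e^{-\tau E}}{1+e^{-\beta E}}d\varrho(E)\quad(0<\tau<\beta),
\qquad\hat G(\o)=\int\frac{d\varrho(E)}{i\o+E}
\end{equation}
with a probability measure $\varrho$, and $G_x(\beta-)=\<n_{x\ua}\>$. The
function $F=F_x$ is continuous and $F_x(0)=\<\D_x\>$. By the symmetries
$\hat F(\o)=\<P_\o\>=\<\oP_\o\>$ is real and even. By Lemma \ref{lem_LY} (i)
$1+z\hat F(\o)\ne0$ for $\Re z>0$. Thus
\begin{equation}\label{eq_F}
\hat F(\o)=\hat F(-\o)\ge0,\qquad\text{and so }|F(\tau)|\le F(0).
\end{equation}

Let $\<\cdot\>_0$ be the expectation for a single site with the Hamiltonian
$\mathsf h$ of \eqref{eq_H}. We identify antiperiodic functions $G,F$ with
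convolution operators and define the impurity model by
\begin{equation}\label{eq_imp}
\<X\>_{\rm imp}:=\frac{\<Xe^R\>_0}{\<e^R\>_0},\qquad
R:=\sum_\s\opsi_\s G\psi_\s+\opsi_\ua F\opsi_\da+\psi_\da F\psi_\ua.
\end{equation}
By \eqref{eq_holder} the series converge for all integrable $G,F$. We call
$(\mu,\g,G,F)$ a \emph{solution} if $\g\ge0$, $G$ has the form
\eqref{eq_spectral}, $F$ is continuous and satisfies \eqref{eq_F},
$\<e^R\>_0\ne0$ and
\begin{equation}\label{eq_dmft}
G(\tau)=\<\psi_\ua(\tau)\opsi_\ua(0)\>_{\rm imp},\qquad
F(\tau)=\<\psi_\da(0)\psi_\ua(\tau)\>_{\rm imp}.
\end{equation}
These are the DMFT equations of the Bethe lattice. The \emph{density} of a
solution is $\rho:=2G(\beta-)$. A solution is \emph{normal} if $\g=0$ and
$F=0$.

\begin{remark}\label{rem_bath}
Let $F=0$ and let $G$ be given by \eqref{eq_spectral} with a finite sum
$\varrho=\sum_lp_l\delta_{E_l}$. Couple the site to non-interacting sites of
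energies $E_l$ by hopping amplitudes $\sqrt{p_l}$. The coupling has norm at
most $2$, and by \eqref{eq_dyson} and Wick's theorem this finite system
reproduces \eqref{eq_imp}. Every probability measure is a weak limit of
such $\varrho$. Therefore $\<e^R\>_0\ge e^{-2\beta}$ whenever $F=0$, and
$\<\cdot\>_{\rm imp}$ then inherits \eqref{eq_holder}, the symmetries and
Lemma \ref{lem_LY}.
\end{remark}

\section{Instability of the normal solutions}\label{sec_inst}

\subsection{Necessary notions}

In this section $U<0$, $\beta\ge2$, and $\<\cdot\>$ is the expectation
\eqref{eq_imp} for a normal solution with $|\mu|\le\mu_0$. We write $C$ for
positive constants depending only on $U,\mu_0$.

Set $g_{\o\nu}:=\psi_\o\opsi_\nu$, so that $g_{\o\nu}^c=g_{-\o,-\nu}$. Define
\begin{equation}\label{eq_X}
\cX(\o,\nu):=\|g_{\o\nu}\|^2=\<P_\o\oP_\nu\>,\qquad
\chi(\o):=\sum_{\nu\in\cM}\cX(\o,\nu).
\end{equation}
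Then $\cX(\o,\nu)=\cX(\nu,\o)=\cX(-\o,-\nu)\ge0$. We have
$\sum_\nu\theta_\la(\nu)P_\nu=\psi_\da\Theta_\la\psi_\ua$, which converges
to $\int\D$ inside expectations. By monotone convergence and
\eqref{eq_holder},
\begin{equation}\label{eq_chi}
\chi(\o)=\beta\<\D(s)\oP_\o\>=\beta\<P_\o\D^*(s)\>,\qquad
\sum_\o\chi(\o)\le\beta^2
\end{equation}
for any $s$. In particular $\cX$ is a compact self-adjoint operator on
$l^2(\cM)$. Also $\chi(\o)\ge\|g_{\o\o}\|^2\ge|\hat G(\o)|^2>0$.

\begin{theorem}\label{thm_inst}
If $\|\cX\|\le1$, the density satisfies
$\min\{\rho,2-\rho\}\le C/\log\beta$.
\end{theorem}

For the proof set $W(\o):=i\o-\mu-\hat G(\o)$. By \eqref{eq_spectral}
$|W(\o)|\ge|\o|$. For $\O\in\frac{2\pi}\beta\Z$ set
\[
\cX_\O(\o,\nu):=\sqrt{\cX(\o,\nu)\cX(\o+\O,\nu+\O)}.
\]
Finally set $\Lambda:=100(1+|U|+\mu_0)$ and
\[
\cM_0:=\{\o\in\cM\ |\ |\o|\le\Lambda\},\qquad
\cM_1:=\{\o\in\cM\ |\ \Lambda<|\o|\le25\Lambda\}.
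\]

\subsection{General estimation}

In this subsection we do not assume $\|\cX\|\le1$.

\begin{lemma}\label{lem_eom}
For every $\o\in\cM$ there is a function $f_\o$ with
$\|f_\o\|_\infty\le7\chi(\o)$ such that for all $\nu\in\cM$
\[
Y(\nu,\o):=\|W(\nu)g_{\nu\o}-\delta_{\nu\o}\|^2
=\frac1\beta\bigl(|U|\chi(\o)+U^2\hat f_\o(\nu)\bigr).
\]
\end{lemma}

\begin{proof}
Let $b_\ua:=(n_\da-\frac12)c_\ua$ and $b_\da:=(n_\ua-\frac12)c_\da$. Then
$[\mathsf h,c_\s]=\mu c_\s-Ub_\s$ and $\{c_\ua,b_\da\}=-\D$. If we
differentiate $\<\psi_\s(s)Xe^R\>_0$ with respect to $s$, we obtain the
commutator with $\mathsf h$ and contact terms from the jumps of the time
ordering. The contact term with $e^R$ is $(G\psi_\s)(s)$. So inside
$\<\cdot\>$ the field $(\partial_s-\mu-G)\psi_\s$, whose Fourier modes are
$W(\nu)\psi_{\s,\nu}$, equals $-Ub_\s$ plus the contact terms with $X$.

We use this rule in $Y(\nu,\o)$, first for the spin $\da$ and then for the
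spin $\ua$. The contact terms with $\opsi_{\da,-\o}$ and $\opsi_{\ua,\o}$
cancel the two terms $\delta_{\nu\o}$. The only other contact term is the
one between $\psi_\ua(s)$ and $b_\da(s')$. The result is
\[
Y(\nu,\o)=\iint e_\nu(s')\overline{e_\nu(s)}
\Bigl(U^2\<b_\da(s')b_\ua(s)\oP_\o\>-U\delta(s-s')\<\D(s)\oP_\o\>\Bigr)ds\,ds'.
\]
By \eqref{eq_chi} this is the claimed formula with
$f_\o(s-s'):=\beta\<b_\da(s')b_\ua(s)\oP_\o\>$.

To bound $f_\o$ let $s\ne s'$ and $u(s):=\psi(s)\opsi_\o$. Then
$\|u(s)\|^2=\chi(\o)/\beta$ and
\[
f_\o(s-s')=\beta\Bigl(\bigl(n(s)-\tfrac12\bigr)u(s'),\
\bigl(n(s')-\tfrac12\bigr)u(s)\Bigr).
\]
By gauge invariance,
\[
\Bigl\<\exp\Bigl(z\bigl(\D(s)+\D(s')+\D^*(s'+0)
+\beta\chi(\o)^{-1}\oP_\o\bigr)\Bigr)\Bigr\>=1+c_2z^2+c_4z^4.
\]
Here $|c_2|\le4$ by \eqref{eq_holder} and \eqref{eq_chi}. Since
$\D^*\D=n_\ua n_\da$, we have $c_4=\beta\chi(\o)^{-1}\|n(s')u(s)\|^2$. A
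pair field at a sharp time is a limit of pair sources with non-negative
kernels of rank one. So by Lemma \ref{lem_LY} (i) and Hurwitz' theorem the
polynomial has no zero with $\Re z>0$. Its roots in $z^2$ are therefore
negative, whence $c_4\le c_2^2/4\le4$. Thus
$\|(n(s')-\frac12)u(s)\|\le\frac52\|u(s)\|$, and Schwarz' inequality gives
$|f_\o|\le\frac{25}4\chi(\o)$.
\end{proof}

The next lemma is the only place where $U\ne0$ is essential.

\begin{lemma}\label{lem_spread}
\begin{enumerate}[(i)]
\item For every $\o$, $\cX(\nu,\o)>0$ if $|\nu|$ is large enough.
\item $\sum_{\nu\in\cM_1}\cX(\nu,\o)\ge C^{-1}\chi(\o)$ for all $\o\in\cM_0$.
\item $\chi(\o)\le2\sum_{\nu\in\cM_0}\cX(\nu,\o)+4\o^{-2}1_{|\o|>\Lambda}$
 for all $\o\in\cM$.
\end{enumerate}
\end{lemma}

\begin{proof}
The claim (i) follows from Lemma \ref{lem_eom} and the Riemann--Lebesgue
lemma. Let $\la\ge\Lambda$. The kernel of $\Theta_\la$ has $L^1$-norm at
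most $1$, so $|\beta^{-1}\sum_\nu\theta_\la(\nu)\hat f_\o(\nu)|\le7\chi(\o)$.
Also $|\beta^{-1}\sum_\nu\theta_\la(\nu)-\la/(2\pi)|\le2$. Since
$2+7|U|\le0.07\la$, Lemma \ref{lem_eom} gives
\[
\tfrac2{25}|U|\la\chi(\o)\le\sum_\nu\theta_\la(\nu)Y(\nu,\o)
\le\tfrac14|U|\la\chi(\o).
\]
As $Y\ge0$ and $\theta_\la\le1_{[-\la,\la]}\le2\theta_{2\la}$, it follows that
\begin{equation}\label{eq_window}
\tfrac2{25}|U|\la\chi(\o)\le\sum_{|\nu|\le\la}Y(\nu,\o)\le|U|\la\chi(\o).
\end{equation}
Taking $\la=25\Lambda$ and $\la=\Lambda$ we obtain
$\sum_{\nu\in\cM_1}Y(\nu,\o)\ge|U|\Lambda\chi(\o)$. For $\o\in\cM_0$ and
$\nu\in\cM_1$ we have $Y(\nu,\o)=|W(\nu)|^2\cX(\nu,\o)$ with
$|W(\nu)|\le26\Lambda$. This proves (ii).

Summing the upper bound of \eqref{eq_window} over dyadic shells gives
\[
\sum_{|\nu|>\Lambda}\nu^{-2}Y(\nu,\o)\le4|U|\Lambda^{-1}\chi(\o)
\le\tfrac14\chi(\o).
\]
Since $\cX(\nu,\o)\le2\nu^{-2}(Y(\nu,\o)+\delta_{\nu\o})$, (iii) follows.
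\end{proof}

The following lemma says that a perturbation of one spin component acts
like a constant if the pair correlation dominating it is small. We use a
consequence of the Helton--Vinnikov theorem (\cite{HV}), proved in this form
in \cite{BB}: a real polynomial $p(z_1,z_2)$ which has no zero with
$\Im z_1,\Im z_2>0$ equals $\pm\det(S_0+z_1S_1+z_2S_2)$ for some real
symmetric matrices with $S_1,S_2\ge0$.

\begin{lemma}\label{lem_szasz}
Let $A,B,M$ be operators which involve finitely many Fourier modes and satisfy
$\left(\begin{smallmatrix}A&M\\M^*&B\end{smallmatrix}\right)\ge0$. Set
\[
Q:=-\opsi_\ua M\psi_\ua,\qquad
\kappa:=\<(\opsi_\ua A\opsi_\da)(\psi_\da B\psi_\ua)\>.
\]
Then $\kappa\ge0$. If $\kappa\le1/4$, then
$|e^{-\<Q\>}\<e^Q\>-1|\le4\kappa$.
\end{lemma}

\begin{proof}
The operators
$E_\pm:=\frac12\left(\begin{smallmatrix}A&\mp iM\\\pm iM^*&B\end{smallmatrix}\right)$
are non-negative. By Lemma \ref{lem_LY} (i), (ii) the polynomial
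\[
p(z_1,z_2):=\<\exp(-i\,\xi(z_1E_++z_2E_-)\zeta)\>
\]
satisfies the assumptions of the quoted theorem. Since $p(0,0)=1$, $S_0$ is
invertible. Set $S:=(S_1+S_2)^{1/2}$ and $T:=SS_0^{-1}S$, and write
$S_1-S_2=SJS$ with $J$ real and $\|J\|\le1$. Then
\[
p(z,z)=\det(1+zT),\qquad p(z,-z)=\det(1+zTJ).
\]
By gauge invariance $p(z,z)=1-\kappa z^2+O(z^4)$, so that
$\Tr T^2=2\kappa$. By \eqref{eq_block} $p(z,-z)=\|e^{-z\opsi M\psi}\|^2$ for
real $z$, so that $\Tr TJ=2\Re\<Q\>$. Any matrix $Z$ satisfies
$|\det(1+Z)|^2\le\exp\Tr(Z+Z^*+Z^*Z)$. Hence
\[
|\<e^Q\>|^2\le\|e^{-\opsi M\psi}\|^2\le e^{2\Re\<Q\>+\kappa}.
\]
For $z\in\C$ apply this to $|z|A,|z|B,zM$. The entire function
$f(z):=e^{-z\<Q\>}\<e^{zQ}\>$ then satisfies
$|f(z)|\le e^{\kappa|z|^2/2}$, $f(0)=1$ and $f'(0)=0$. By Cauchy's estimate
its $n$-th Taylor coefficient is at most $e^{1/2}\kappa^{n/2}$ in modulus.
Summing over $n\ge2$ gives the result.
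\end{proof}

\subsection{The Ward identity}

\begin{lemma}\label{lem_ward}
If $\|\cX\|\le1$, then
\[
\|\chi\|_{l^1}+\|\chi\|_{l^2}^2\le C\beta,\qquad
\int_0^\beta G(\tau)d\tau\le C.
\]
\end{lemma}

\begin{proof}
The sets $\cM_0,\cM_1$ have at most $C\beta$ elements. Lemma
\ref{lem_spread} (iii) gives
$\|\chi\|_{l^2}\le2\|\cX1_{\cM_0}\|_{l^2}+C\sqrt\beta\le C\sqrt\beta$. Summing
the same inequality over $\o$ gives
$\|\chi\|_{l^1}\le2\sum_{\nu\in\cM_0}\chi(\nu)+C\beta\le C\beta$.

Next we bound the resolvent of the low frequency block. Let $\cX^{ij}$ be
the block of $\cX$ with rows in $\cM_i$ and columns in $\cM_j$, and let a dot
denote the scalar product of $l^2(\cM_0)$. Take $\phi\ge0$ on $\cM_0$ and
test $1-\cX\ge0$ with the vector $\phi\oplus\cX^{10}\phi$. Since
$\cX^{11}$ has non-negative entries,
\begin{equation}\label{eq_thouless}
\phi\cdot(1-\cX^{00})\phi\ge\|\cX^{10}\phi\|_{l^2}^2
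\ge\frac{\|\cX^{10}\phi\|_{l^1}^2}{|\cM_1|}\ge\frac{(\chi\cdot\phi)^2}{C\beta}.
\end{equation}
The last step uses Lemma \ref{lem_spread} (ii). Taking a Perron--Frobenius
vector as $\phi$ shows that $\|\cX^{00}\|<1$. So
$w:=(1-\cX^{00})^{-1}\chi$ is a positive even function on $\cM_0$. Taking
$\phi=w$ gives $\chi\cdot w\le C\beta$. Summing $w=\chi+\cX^{00}w$ over
$\cM_0$, we obtain
\begin{equation}\label{eq_w}
\|w\|_{l^1}\le\|\chi\|_{l^1}+\chi\cdot w\le C\beta.
\end{equation}

Now we derive the Ward identity. The operator $S^-:=c_\da^*c_\ua$ commutes
with $\mathsf h$. Let $\vartheta$ be a smooth $\beta$-periodic function.
Inserting $e^{-\int\vartheta'S^-}$ into $\<\cdot\>_0$ conjugates each
operator at time $\tau$ by $e^{\vartheta(\tau)S^-}$. That is, it performs the
substitution
\[
\psi_\da\to\psi_\da-\vartheta\psi_\ua,\qquad
\opsi_\ua\to\opsi_\ua+\vartheta\opsi_\da.
\]
Apply this to $\psi_{\da,\o+\O}\opsi_{\ua,\o}e^R$, keep the terms linear in
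$\vartheta$ and take $\vartheta(\tau)=e^{i\O\tau}$. By \eqref{eq_dmft} we
obtain
\[
\hat G(\o+\O)-\hat G(\o)=-\sum_\nu\bigl(W(\nu+\O)-W(\nu)\bigr)
\bigl(g_{\o+\O,\nu+\O}^c,\,g_{\nu\o}\bigr).
\]
The scalar product is bounded by $\cX_\O(\o,\nu)$, so the sum converges
absolutely.

Let $0<\O\le2$ and set $D(\o):=|\hat G(\o+\O)-\hat G(\o)|/\O$. Then
$D\le\cX_\O(1+D)$. Let $J:=\{\nu\ |\ \nu,\nu+\O\in\cM_0\}$. By
\eqref{eq_spectral} $D(\nu)\le|\nu|^{-1}|\nu+\O|^{-1}\le1$ for $\nu\notin J$.
Set
\[
\chi_\O(\o):=\sqrt{\chi(\o)\chi(\o+\O)},\qquad
w_\O(\o):=\sqrt{w(\o)w(\o+\O)}.
\]
By Schwarz' inequality we have for $\o\in J$
\begin{align*}
D(\o)&\le2\chi_\O(\o)+\sum_{\nu\in J}\cX_\O(\o,\nu)D(\nu),\\
w_\O(\o)&\ge\chi_\O(\o)+\sum_{\nu\in J}\cX_\O(\o,\nu)w_\O(\nu).
\end{align*}
Let $r:=\max_JD/w_\O$. At a maximum point these inequalities give
$rw_\O\le2\chi_\O+r(w_\O-\chi_\O)$, hence $r\le2$. For $0<\o\le1$ we use this
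bound with $\O=2\o$ at the point $-\o$. It reads
\[
\int\frac{d\varrho(E)}{\o^2+E^2}\le2w(\o).
\]
For $|\o|>1$ the left-hand side is at most $\o^{-2}$. By \eqref{eq_w} we
conclude that
\[
\int_0^\beta G(\tau)d\tau=\int\frac{\tanh(\beta E/2)}Ed\varrho(E)
=\frac2\beta\sum_{\o\in\cM}\int\frac{d\varrho(E)}{\o^2+E^2}\le C.\qedhere
\]
\end{proof}

\subsection{The final estimation}

\begin{proof}[Proof of Theorem \ref{thm_inst}]
For $l\in[\sqrt\beta,\beta]$ set $\alpha(\tau):=2\pi\min\{\tau/l,1\}$ on
$[0,\beta]$. Let $K$ be the operator $G-e^{-i\alpha}Ge^{i\alpha}$. First we
show that for some $l$
\begin{equation}\label{eq_small}
\|\alpha'\|_{L^2}^2+\|K\|_{HS}^2\le\frac C{\log\beta},
\end{equation}
where $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. The first term is
$4\pi^2/l$. Write $|s|_\beta:=\min\{s,\beta-s\}$. Regarding $e^{i\alpha}$ as
a periodic function, we have
\[
\int_0^\beta|e^{i\alpha(\tau+s)}-e^{i\alpha(\tau)}|^2d\tau
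\le C\min\{|s|_\beta^2/l,\ l\}.
\]
The function $G$ is positive and convex on $(0,\beta)$, so Lemma
\ref{lem_ward} implies $G(s)\le C/|s|_\beta$. Therefore
\[
\|K\|_{HS}^2\le C\int_0^\beta G(s)\min\{|s|_\beta/l,\ l/|s|_\beta\}ds.
\]
By Lemma \ref{lem_ward} the integral of the right-hand side with respect to
$dl/l$ is at most $C$. The interval $[\sqrt\beta,\beta]$ has measure
$\frac12\log\beta$. This proves \eqref{eq_small} for some $l$, which we fix.

The operator $n_\ua$ commutes with $\mathsf h$. Inserting
$e^{-i\int\alpha'(n_\ua-1/2)}$ into $\<\cdot\>_0$ therefore performs the
substitution $\psi_\ua\to e^{-i\alpha}\psi_\ua$,
$\opsi_\ua\to e^{i\alpha}\opsi_\ua$ and produces the factor
$e^{-2\pi i(n_\ua-1/2)}=-1$. Consequently
\begin{equation}\label{eq_twist}
\<e^Q\>=-1,\qquad
Q:=-i\int\alpha'\left(n_\ua-\tfrac12\right)-\opsi_\ua K\psi_\ua.
\end{equation}
On the other hand, by \eqref{eq_dmft}
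\[
\<Q\>=-i\pi(\rho-1)+\iint\bigl(1-e^{-i\alpha(\tau)+i\alpha(\tau')}\bigr)
G(\tau-\tau')G(\tau'-\tau)d\tau d\tau'.
\]
Exchanging $\tau$ and $\tau'$ shows that the double integral is real. Hence
\begin{equation}\label{eq_arg}
e^{-\<Q\>}\<e^Q\>\in e^{i\pi\rho}\,\R_{>0}.
\end{equation}

It remains to show that this number is close to $1$. Set
\[
M:=\Theta_\la(i\alpha'+K)\Theta_\la,\quad
A:=\Theta_\la(\alpha'+|K^*|)\Theta_\la,\quad
B:=\Theta_\la(\alpha'+|K|)\Theta_\la,
\]
where $|K|:=(K^*K)^{1/2}$. These operators satisfy the assumption of Lemma
\ref{lem_szasz}. Let $Q_\la:=-\opsi_\ua M\psi_\ua$. Since the kernel of
$\Theta_\la$ is even, $(\Theta_\la\opsi)(s)(\Theta_\la\psi)(s)$ converges to
$\frac12(c^*c-cc^*)(s)=n(s)-\frac12$ inside expectations. By
\eqref{eq_holder} and dominated convergence, $\<Q_\la\>\to\<Q\>$ and
$\<e^{Q_\la}\>\to\<e^Q\>$ as $\la\to\infty$.

We estimate the number $\kappa$ of Lemma \ref{lem_szasz} in the basis
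$(e_\o)$. By time translation invariance,
\begin{align*}
\kappa&=\sum_{\O,\o,\nu}B_{\o+\O,\o}\,A_{\nu,\nu+\O}\,
(g_{\o+\O,\nu+\O},g_{\o\nu})\\
&\le\sum_{\O,\o,\nu}|B_{\o+\O,\o}|\,\cX_\O(\o,\nu)\,|A_{\nu,\nu+\O}|.
\end{align*}
By Parseval's identity we can write
\[
|A_{\nu,\nu+\O}|\le\beta^{-1/2}a_\O+A_\O(\nu),\qquad
|B_{\o+\O,\o}|\le\beta^{-1/2}a_\O+B_\O(\o),
\]
where $\sum_\O a_\O^2=\|\alpha'\|_{L^2}^2$ and
$\sum_\O\|A_\O\|_{l^2}^2=\sum_\O\|B_\O\|_{l^2}^2=\|K\|_{HS}^2$. Moreover
$\cX_\O(\o,\nu)\le\frac12(\cX(\o,\nu)+\cX(\o+\O,\nu+\O))$. So Lemma
\ref{lem_ward} gives
\[
\|\cX_\O\|\le1,\qquad\|\cX_\O1\|_{l^1}+\|\cX_\O1\|_{l^2}^2\le C\beta.
\]
These bounds and \eqref{eq_small} yield
\[
\kappa\le C\sum_\O\bigl(a_\O^2+\|A_\O\|_{l^2}^2+\|B_\O\|_{l^2}^2\bigr)
\le\frac C{\log\beta}
\]
uniformly in $\la$. For large $\beta$ Lemma \ref{lem_szasz} now gives
$|e^{-\<Q\>}\<e^Q\>-1|\le C/\log\beta$. By \eqref{eq_arg} the distance from
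$\pi\rho$ to $2\pi\Z$ is at most $C/\log\beta$, as claimed. For bounded
$\beta$ the claim holds after enlarging $C$.
\end{proof}

\section{Proof of the theorem}\label{sec_proof}

We return to the Hamiltonian \eqref{eq_H} and fix $U<0$, $\delta\in(0,1)$.
Let $\g\le1$ and $\beta\ge2$. The operator
$\eta_\s:=k^{-1/2}\sum_{y\sim x}c_{y\s}$ has norm $1$. So
$\|[c_{x\ua},\sH]+\mu c_{x\ua}\|\le2+|U|$, and the measure $\varrho$ of $G_x$
satisfies
\begin{equation}\label{eq_moment}
\int(E+\mu)^2d\varrho(E)\le2(2+|U|)^2.
\end{equation}
By \eqref{eq_spectral} and Chebyshev's inequality there is
$\mu_0=\mu_0(U,\delta)$ such that
$\rho_\G(\mu,\g)\in[\delta/2,2-\delta/2]$ implies $|\mu|\le\mu_0$. With the
constant of Theorem \ref{thm_inst} choose $\beta_0\ge2$ so that
$C/\log\beta_0<\delta/2$. From here we fix $\beta\ge\beta_0$.

Let $\mathcal S$ be the set of solutions which have $|\mu|\le\mu_0$,
$\g\le1$, $\rho\in[\delta/2,2-\delta/2]$ and satisfy \eqref{eq_moment}. By
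Theorem \ref{thm_inst} every normal solution in $\mathcal S$ has
$\|\cX\|>1$.

\subsection{Absence of small solutions}

\begin{lemma}\label{lem_gap}
There exists $m_0>0$ such that every solution in $\mathcal S$ with
$F(0)\le m_0$ is normal.
\end{lemma}

\begin{proof}
Otherwise there are solutions $(\mu_j,\g_j,G_j,F_j)\in\mathcal S$ which are
not normal and have $F_j(0)\to0$. By \eqref{eq_F} $F_j\to0$ uniformly. By
\eqref{eq_moment} we may assume that $\mu_j$, $\g_j$ converge and that the
measures $\varrho_j$ converge weakly. By dominated convergence and Remark
\ref{rem_bath} the limit $(\mu,\g,G,0)$ belongs to $\mathcal S$.

We claim that $\g=0$. Keep $\mu$, $G$ and $F=0$ fixed, and regard
$\log(\<e^R\>_0\Tr e^{-\beta\mathsf h})$ as a function of $\g\in\R$. It is
analytic and even. By Remark \ref{rem_bath} it is convex and unbounded.
Thus its derivative $2\beta\<\D\>_{\rm imp}$ vanishes only at $\g=0$, and the
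claim follows from \eqref{eq_dmft}.

Let $\cX,\chi$ belong to this normal solution. Near it, the right-hand side
of the second equation of \eqref{eq_dmft} is an analytic function of
$(\mu,\g,G,F)\in\R^2\times(L^2)^2$ with values in $L^2$. By gauge invariance
it vanishes whenever $\g=0$ and $F=0$. The part of $R$ containing $F$ is
$\sum_\nu\hat F(\nu)(P_\nu+\oP_\nu)$. By \eqref{eq_X} and \eqref{eq_chi} we
obtain in $l^2(\cM)$
\[
\hat F_j=\g_j\chi+\cX\hat F_j+o(s_j),\qquad
s_j:=\g_j+\|\hat F_j\|_{l^2}>0.
\]
Since $\cX$ is compact, a subsequence of $(\g_j,\hat F_j)/s_j$ converges in
norm to some $(a,\phi)\ne0$ with $a\ge0$, $\phi\ge0$ and
$\phi=a\chi+\cX\phi$. Then $\phi\ne0$ and $\cX\phi\le\phi$. By Lemma
\ref{lem_spread} (i) $\phi(\nu)>0$ for all large $|\nu|$, and by the same
lemma $\phi>0$ everywhere. The Schur test gives $\|\cX\|\le1$, which is a
contradiction.
\end{proof}

\subsection{The limit of large degree}

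For each $k$ let $r(k)$ be the distance provided by Lemma \ref{lem_odd}. We
call a triple $(\G,\mu,\g)$ \emph{$\eps$-admissible} if
\begin{itemize}
\item $\G$ is an $\eps$-expander of some degree $k$,
\item at most $\eps|\G|$ vertices lie on a cycle of length at most $r(k)+2$,
\item $(\eps|\G|)^{-1}\le\g\le1$ and
 $\rho_\G(\mu,\g)\in[\delta/2,2-\delta/2]$.
\end{itemize}

\begin{proposition}\label{prop_limit}
Let $(\G_j,\mu_j,\g_j)$ be $\eps_j$-admissible with $\eps_j\to0$. Then along
a subsequence $\g_j\to\g$ and $m_{\G_j}(\mu_j,\g_j)\to F(0)$ for some
$(\mu,\g,G,F)\in\mathcal S$.
\end{proposition}

\begin{proof}
We mostly omit the index $j$. Since $[\sH,c_{x\s}]$ is uniformly bounded,
the functions $\mathcal G_x:=(G_x,F_x)$ are uniformly Lipschitz on
$(0,\beta)$. Pass to a subsequence along which $\mu_j\to\mu$, $\g_j\to\g$
and the average $\overline{\mathcal G}:=|\G|^{-1}\sum_x\mathcal G_x$
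converges uniformly to some $(G,F)$. The properties \eqref{eq_spectral},
\eqref{eq_F}, \eqref{eq_moment} and the bounds on the density pass to the
limit. It remains to prove $\<e^R\>_0\ne0$ and \eqref{eq_dmft}.

\medskip
\emph{Step 1. Choice of a vertex.} Set $O_y:=\D_y+\D_y^*$, which has norm $1$.
The Duhamel covariance
\[
\mathcal C(y,y'):=\frac1\beta\int_0^\beta\<O_y(s)O_{y'}(0)\>ds-\<O_y\>\<O_{y'}\>
\]
is a positive semi-definite matrix with $\mathcal C(y,y)\le1$. For
$f:\G\to\{\pm1\}$ consider $\log\<\exp(z\int\sum_yf_yO_y)\>$. By Lemma
\ref{lem_LY} (i), applied to the Hamiltonian without the field, this
function is analytic for $|z|<\g_j$. Its real part is at most
$\beta\g_j|\G|$ there. The Borel--Carath\'eodory inequality for its second
derivative gives $f\cdot\mathcal Cf\le4|\G|/(\beta\g_j)$. The eigenvectors of
$\sA$ for the eigenvalues $\pm1$ are of this form. Hence
\[
\frac1{|\G|}\Tr(\sA\mathcal C\sA)\le\eps_j^2+\frac8{\beta\g_j|\G|}\to0.
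\]
The function $x\mapsto\mathcal G_x$ is invariant under automorphisms. So in
the bipartite case it is orthogonal to $(-1)^x$, and in either case
\[
\frac1{|\G|}\sum_x\|(\sA\mathcal G)_x-\overline{\mathcal G}\|_{L^2}^2
\le2\beta\eps_j^2\to0.
\]
By Markov's inequality there are sets $\G_j'\subset\G_j$ with
$|\G'_j|/|\G_j|\to1$ such that no $x\in\G_j'$ lies on a cycle of length at
most $r(k)+2$ and, uniformly on $\G_j'$,
\begin{equation}\label{eq_good}
(\sA\mathcal C\sA)(x,x)\to0,\qquad(\sA\mathcal G)_x\to(G,F)\text{ in }L^2.
\end{equation}
Take any $x=x_j\in\G'_j$. Let
$\sV:=-\sum_\s(c_{x\s}^*\eta_\s+\eta_\s^*c_{x\s})$, so that $\|\sV\|\le2$.
Let $\<\cdot\>'$ be the expectation for $\sH-\sV$, in which $x$ is decoupled
from the other sites.

\medskip
\emph{Step 2. Averages over the neighbors do not fluctuate.} Let $Q$ be a
source with bounded kernels on a single site, and let $Q_y$ be its copy at
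$y$. Set $[Q]:=k^{-1}\sum_{y\sim x}Q_y$, $[O]:=k^{-1}\sum_{y\sim x}O_y$ and
\[
p_j(z,\la):=\Bigl\<\exp\Bigl(z[Q]+\la\int[O]\Bigr)\Bigr\>'.
\]
By \eqref{eq_holder} these entire functions are bounded by
$e^{C_Q|z|+\beta|\la|}$, where $C_Q$ does not depend on $j$. By Lemma
\ref{lem_LY} (i) they have no zero with $\Re\la>\|\mathbb K_Q\||z|$. Consider
a subsequence along which $p_j\to p$ locally uniformly and $\<[O]\>\to a$.
By \eqref{eq_good} and Lemma \ref{lem_conc} with $B=[O]-\<[O]\>$,
\[
p(z,\la)=e^{\beta a\la}p(z,0).
\]
By Hurwitz' theorem the left-hand side is not zero if $\Re\la$ is large. So
$p(z,0)$ has no zeros at all. Being of exponential type, it is the
exponential of a linear function. This proves
$\<[Q]^n\>'-(\<[Q]\>')^n\to0$ for every $n$. By polarization,
\begin{equation}\label{eq_factor}
\<[Q_1]\cdots[Q_n]\>'-\<[Q_1]\>'\cdots\<[Q_n]\>'\to0.
\end{equation}

\medskip
\emph{Step 3. The bath is Gaussian.} Expand an $n$-point function of the
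fields $\eta_\s,\eta_\s^*$ in $\<\cdot\>'$ as $k^{-n/2}$ times a sum over
$n$-tuples of neighbors of $x$. Distinct neighbors are at distance larger
than $r(k)$ in $\G\setminus\{x\}$. By Lemma \ref{lem_odd} the tuples in which
some neighbor occurs an odd number of times contribute at most $k^{n/2-k}$
for $k\ge n$. Among the other tuples, those in which some neighbor occurs
four or more times contribute $O(1/k)$. Up to $O(1/k)$, what remains is a
signed sum over pairings of the $n$ fields, where each pair is replaced by
a bilinear averaged over the neighbors. By \eqref{eq_factor} the
expectation of the product of these averages factorizes in the limit. The
factorization holds after integration against products of bounded
functions of the times. Since the correlation functions are bounded, it
then holds against all integrable functions.

The same argument applies in the presence of an extra factor $[Q]$. Using it
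in each term of the Dyson series, we find
\[
\<[Q]e^{-\int\sV}\>'-\<[Q]\>'\<e^{-\int\sV}\>'\to0.
\]
By \eqref{eq_dyson} this means $\<[Q]\>-\<[Q]\>'\to0$. The limit of $\<[Q]\>$
is determined by \eqref{eq_good}. We conclude that the correlation
functions of $\eta_\s,\eta_\s^*$ in $\<\cdot\>'$ converge weakly to those
given by Wick's rule with the $2$-point functions $G,F$.

\medskip
\emph{Step 4. Conclusion.} Contracting the bath fields in
$\frac12(\int\sV)^2$ with these $2$-point functions gives exactly the form $R$
of \eqref{eq_imp}. The $n$-th term of the Dyson series is bounded by
$(2\beta)^n/n!$. Hence for any product $X$ of fields at $x$
\[
\<Xe^{-\int\sV}\>'\to\<Xe^R\>_0.
\]
By \eqref{eq_dyson} $\<e^R\>_0\ge e^{-2\beta}$, and $\mathcal G_{x_j}(\tau)$
converges to the right-hand sides of \eqref{eq_dmft}. This holds for every
choice of $x_j\in\G_j'$, so the average $\overline{\mathcal G}(\tau)$ has the
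same limit. This is \eqref{eq_dmft}.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $m_0$ be as in Lemma \ref{lem_gap}. There exists $\eps>0$ such that every
$\eps$-admissible triple satisfies
\begin{equation}\label{eq_forbidden}
m_\G(\mu,\g)\ne m_0,\qquad\text{and }m_\G(\mu,\g)>m_0\text{ if }\g=1.
\end{equation}
Indeed, otherwise Proposition \ref{prop_limit} gives an element of
$\mathcal S$ with $F(0)=m_0$, or one with $\g=1$ and $F(0)\le m_0$. Both
contradict Lemma \ref{lem_gap}.

Let $(\G,\mu,\g)$ be $\eps$-admissible. On a finite graph $\rho_\G$ is smooth
and increases from $0$ to $2$ with $\partial_\mu\rho_\G>0$. So we can raise
the field to $1$ along a continuous curve of constant density. All the
triples on this curve are $\eps$-admissible. By \eqref{eq_forbidden} and
continuity,
\begin{equation}\label{eq_lower}
m_\G(\mu,\g)>m_0\quad\text{for every $\eps$-admissible triple.}
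\end{equation}

Now let $\G=\G_L$, $\mu=\mu_L$ be as in the theorem with $L$ large. The
pressure $p(\mu,\g):=(\beta|\G|)^{-1}\log\Tr e^{-\beta\sH}$ is convex, with
$\partial_\mu p=\rho_\G\in[0,2]$ and $\partial_\g p=2m_\G\in[-1,1]$. Set
$\g':=(\eps|\G|)^{-1}$ and $s:=4\g'/\delta$. By convexity
\[
\rho_\G(\mu+s,\g')\ge\frac{p(\mu+s,\g')-p(\mu,\g')}s
\ge\rho_\G(\mu,0)-\frac{2\g'}s\ge\frac\delta2.
\]
Similarly $\rho_\G(\mu-s,\g')\le2-\delta/2$. Thus $(\G,\mu',\g')$ is
$\eps$-admissible for some $\mu'$ with $|\mu'-\mu|\le s$, and
\eqref{eq_lower} gives $m_\G(\mu',\g')>m_0$.

(i): Fix $\g>0$. Since $s,\g'\to0$ as $L\to\infty$, convexity gives
\[
2\g\,m_\G(\mu,\g)\ge p(\mu,\g)-p(\mu,0)
=p(\mu',\g)-p(\mu',\g')+o(1)\ge2\g m_0+o(1).
\]

(ii): The Hamiltonians with the parameters $(\mu',\g')$ and $(\mu,0)$ differ
by an operator of norm at most $(1+8/\delta)/\eps$. The operator
$B:=|\G|^{-1}\sum_x(\D_x+\D_x^*)$ has expectation larger than $2m_0$ for the
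first of them. By Lemma \ref{lem_conc} with $n=0$, the second satisfies
$\mathcal D(B)\ge\kappa$ for some $\kappa>0$ depending only on
$U,\delta,\beta$. By gauge invariance and $\|[\D_x,\D_x^*]\|=1$,
\[
\kappa\le\mathcal D(B)\le\<B^2\>_{\G,\mu,0}
\le\frac2{|\G|^2}\sum_{x,y}\<\D_x^*\D_y\>_{\G,\mu,0}+\frac1{|\G|}.
\]
The theorem holds with $c:=\min\{m_0,\kappa/2\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_neel}]
Let $\mu=\g=0$. The unitary transformation
$c_{x\da}\to(-1)^xc_{x\da}^*$, $c_{x\ua}\to c_{x\ua}$ preserves the hopping
term, changes the sign of $U$ and maps $\D_x$ to $(-1)^xS_x^-$. By
particle-hole symmetry the attractive model has density $1$. By spin
rotation invariance of the repulsive model
$\<\mathbf S_x\cdot\mathbf S_y\>=\frac32\<S_x^+S_y^-\>$. So the claim follows
from Theorem \ref{thm_main} (ii).
\end{proof}

\appendix
\section{General lemmas for the infinite-volume limit}\label{app}

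For an even self-adjoint operator $B$ set
$\mathcal D(B):=\beta^{-1}\int_0^\beta\<B(s)B(0)\>_\sH ds$. The integrand is
convex and symmetric about $\beta/2$. Hence
\begin{equation}\label{eq_duhamel}
\<B(\beta/2)B(0)\>_\sH\le\mathcal D(B)\le\<B^2\>_\sH.
\end{equation}

\begin{lemma}\label{lem_conc}
For any $\beta,v,\eta>0$ and $n\ge0$ there exists $\kappa>0$ with the following
property. Let $\sH,\sV,B$ be even self-adjoint operators on a
finite-dimensional Fock space with $\|\sV\|\le v$, $\|B\|\le2$ and
$\mathcal D(B)\le\kappa$. Then for all $A_i$ with $\|A_i\|\le1$ and all times
$\tau_i$,
\[
\int_0^\beta|\<B(s)A_1(\tau_1)\cdots A_n(\tau_n)\>_{\sH+\sV}|\,ds\le\eta.
\]
\end{lemma}

\begin{proof}
By \eqref{eq_holder} the Dyson series in \eqref{eq_dyson} converges
uniformly. So it suffices to treat $\sV=0$ for every $n$. Let $\mathsf D$ be
the Gibbs density matrix and let $0<a\le1/4$. Suppose that the distance from
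$s$ to every $\tau_i$ in $\R/\beta\Z$ is at least $a\beta$. By H\"older's
inequality and complex interpolation of Schatten norms, the integrand is
then at most
\[
\|\mathsf D^aB\mathsf D^a\|_{1/(2a)}
\le\|B\|^{1-4a}\|\mathsf D^{1/4}B\mathsf D^{1/4}\|_2^{4a}\le2\kappa^{2a}.
\]
The last step uses \eqref{eq_duhamel}. The remaining values of $s$ have
measure at most $2na\beta$. Choose first $a$ and then $\kappa$ small.
\end{proof}

\begin{lemma}\label{lem_odd}
Fix $U,\beta,\mu_0,k$. There exists $r(k)$ with the following property.
Consider \eqref{eq_H} on any finite graph with degrees at most $k$, where
$|\mu|\le\mu_0$ and $0\le\g\le1$. Let $A_1,\dots,A_n$ $(n\le k)$ be creation
or annihilation operators at single sites. Suppose that
$I\subset\{1,\dots,n\}$ has odd cardinality, and that the sites labeled by
$I$ are at distance larger than $r(k)$ from the others. Then
$|\<A_1(\tau_1)\cdots A_n(\tau_n)\>|\le k^{-k}$ for all times.
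\end{lemma}

\begin{proof}
We may assume that $n$ is even and $\tau_1>\dots>\tau_n$. Take any sequence
of such systems with fixed $n,I$ and distances tending to infinity. It
suffices to show that the expectations tend to $0$ uniformly along a
subsequence. Write $A^z:=e^{iz\sH}Ae^{-iz\sH}$ and let $\mathsf D$ be the
Gibbs density matrix. The functions
\[
f(z_1,\dots,z_n):=\Tr(\mathsf DA_1^{z_1}\cdots A_n^{z_n})
\]
and their first derivatives are uniformly bounded on the tube
$-\beta\le\Im z_1\le\dots\le\Im z_n\le0$. So a subsequence converges there
locally uniformly to some $f_\infty$.

Fix real $z_1,\dots,z_n$. Let $X$ be the product of the $A_i^{z_i}$ with
$i\in I$, and let $Y$ be the product of the others. By the Lieb--Robinson
bound for lattice fermions (see \cite{HK}), $\|\{A_i^t,A_j^{t'}\}\|\to0$ for
$i\in I$, $j\notin I$ and real $t,t'$. Therefore
$f(z)=\pm\Tr(\mathsf DXY)+o(1)$. Since both $X$ and $Y$ have an odd number
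of factors, $\|\{X^t,Y\}\|\to0$ as well.

The functions $g(w):=\Tr(\mathsf DX^wY)$ are uniformly bounded and
equicontinuous on the strip $-\beta\le\Im w\le0$, and
$g(t-i\beta)=\Tr(\mathsf DYX^t)$. Any limit of them thus satisfies
$g(t-i\beta)=-g(t)$. It extends to a bounded antiperiodic entire function,
so it is zero. Hence $f_\infty=0$ on $\R^n$.

Finally, $w\mapsto f_\infty(w\tau_1,\dots,w\tau_n)$ is continuous on
$-1\le\Im w\le0$, analytic inside and zero on the real line. So it vanishes
at $w=-i$, which is the claim.
\end{proof}

\section*{Supplementary List of Notations}
\begin{center}
\begin{tabular}{lll}
Notation & Description & Reference\\\hline
$\sA$ & average over the neighbors & Subsection \ref{subsec_model}\\
$\rho_\G$, $m_\G$ & density, order parameter & Subsection \ref{subsec_model}\\
$\cM$ & Matsubara frequencies & Subsection \ref{subsec_time}\\
$\Theta_\la$, $\theta_\la$ & frequency cut-off & Subsection \ref{subsec_time}\\
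$P_\o$, $\oP_\o$ & pair fields & Subsection \ref{subsec_time}\\
$(X,Y)$, $\|X\|$ & spin reflection scalar product & Lemma \ref{lem_LY}\\
$G$, $F$ & normal, anomalous Green function & Subsection \ref{subsec_dmft}\\
$\cX$, $\chi$ & pair kernel and its row sums & \eqref{eq_X}
\end{tabular}
\end{center}

\end{document}
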